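\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mass}{\mathfrak m}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\step}[1]{\smallskip\noindent\underline{Step #1.}}

\begin{document}
\title[Operators with a vanishing symmetric part]{Boundary behavior of solutions of divergence form operators with a vanishing symmetric part}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study divergence form operators with matrix $\kappa a+b$, where $a$ is bounded and elliptic, $b$ is anti-symmetric, and $\kappa\to0$. For $n\ge3$ and every $\gamma\in(0,1)$ we construct a periodic $b\in C^\gamma(\mathbb R^n)$ for which Harnack's inequality, interior and boundary H\"older continuity, the doubling property of elliptic measure and the comparison principle in NTA domains hold with constants independent of $\kappa$. The Green's function is comparable to $|x-y|^{2-n}/(\kappa+|x-y|^\gamma)$. In the limit we solve the continuous Dirichlet problem for a purely anti-symmetric matrix. The range of $\gamma$ is sharp, since no Lipschitz $b$ has these properties. We also characterize, by one resolvent inequality, the periodic $C^\gamma$ anti-symmetric parts for which the Green's function bounds hold.
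\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the interior and boundary behavior of solutions of $L=-\divg A\nabla$ in dimension $n\ge3$, when $A=\kappa a+b$ with $a$ bounded, measurable and elliptic, $b$ anti-symmetric, and $\kappa$ tending to zero. For $a=I$ the equation $Lu=0$ reads
$$-\kappa\Delta u+v\cdot\nabla u=0,\qquad v=\Div b,$$
and describes a scalar carried by a steady incompressible flow with molecular diffusivity $\kappa$.

For fixed $\kappa$ the theory is well developed. The estimates of De Giorgi, Nash and Moser led to bounds for the Green's function \cite{LSW,GW}, and to the doubling property of elliptic measure and the comparison principle \cite{CFMS,JK}. Seregin, Silvestre, \v Sver\'ak and Zlato\v s \cite{SSSZ} proved Harnack's inequality for $b\in BMO$, and Qian and Xi \cite{QX} proved Gaussian bounds. Li and Pipher \cite{LP} established the boundary theory for such operators in non-tangentially accessible (NTA) domains; see \cite{HLMP,MP} for later developments. The constants in \cite{SSSZ,QX,LP} depend on the ratio $\norm{b}_{BMO}/\kappa$. For general $b$ this cannot be avoided: if $v$ is constant, then $e^{v\cdot x/\kappa}$ is a positive solution. The counterexamples in \cite{SSSZ} led its authors to expect that one cannot go far beyond scale-invariant conditions on the drift.

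Physical arguments suggest, however, that a flow which is rough at all scales can take the place of diffusion. A random stream matrix with H\"older exponent $\gamma$ should produce an effective diffusivity $r^\gamma$ at scale $r$, whatever the value of $\kappa$ \cite{BCGL}. Superdiffusion for lacunary sums of periodic stream matrices was studied in \cite{BO,O}. Armstrong and Vicol \cite{AV} proved anomalous dissipation for a time-dependent flow by iterated homogenization. The work closest to ours is that of Armstrong, Bou-Rabee and Kuusi \cite{ABK}. For random stream matrices in the perturbative regime $\gamma\ll1$, they proved the predicted superdiffusion and interior H\"older estimates that are uniform in $\kappa$. One is led to ask whether there is a steady flow for which the entire theory of \cite{LP} up to the comparison principle survives the limit $\kappa\to0$, and how regular such a flow can be.

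We answer both questions. For \emph{every} $\gamma\in(0,1)$ we construct a periodic anti-symmetric $b\in C^\gamma$ such that, for all $0<\kappa\le1$ and all measurable elliptic $a$, Harnack's inequality and the boundary estimates hold uniformly in $\kappa$ (Theorem \ref{main}). The Green's function and the elliptic measure satisfy
$$G(x,y)\approx\frac{|x-y|^{2-n}}{\kappa+|x-y|^\gamma},\qquad
\omega^x(\Delta(Q,r))\approx r^{n-2}(\kappa+r^\gamma)\,G(x,A_r(Q))$$
in the usual ranges. In particular, for $r^\gamma\ge\kappa$ the mean exit time from a ball of radius $r$ is comparable to $r^{2-\gamma}$. The exponent $\gamma=1$ is impossible (Proposition \ref{sharp}). To our knowledge, estimates of this kind that are uniform in $\kappa$ were not known for a steady flow outside the perturbative regime, nor up to the boundary. Unlike the fields in \cite{ABK}, ours is built for the purpose, and we make no claim about typical rough flows.

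The proof has two parts. The first applies to every periodic $b\in C^\gamma$. It shows that a single inequality for $\langle f,(\mu+L)^{-1}f\rangle$ implies all the estimates above, and is also necessary for the Green's function bounds (Theorem \ref{green}). The idea of replacing pointwise ellipticity by a coarse-grained condition is developed in \cite{AADKM,AAKT,N}; our proof is independent of those papers. It uses truncations of potentials as in \cite{LSW,GW}, and the growth lemma method of De Giorgi and Landis.

The second part constructs $b$ from the Mikado flows of Daneri and Sz\'ekelyhidi \cite{DS}, and compares energies across scales in the spirit of \cite{AV}. Two further devices are needed. The flux of each large scale is sent through the pipes of the next scale, so that it does not sweep across them; this lets $\gamma$ approach $1$. At regular intervals we use the exact correctors of all the finer scales; this stops errors from accumulating although the ratio of scales is bounded.

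Section \ref{pre} introduces the resolvent inequality. Sections \ref{int}, \ref{gr} and \ref{bd} derive from it the interior estimates, the Green's function bounds and the boundary estimates. Section \ref{con} contains the main theorem and the construction. Section \ref{lim} treats the limit $\kappa\to0$ and the Lipschitz case.

\section{Preliminaries}\label{pre}

Throughout, $n\ge3$ and $0<\gamma<1$. Let $\T_M=\mathbb R^n/M\Z^n$, and let $\norm{\cdot}$ and $\langle\cdot,\cdot\rangle$ be the norm and pairing of the real space $L^2(\T_M)$. The \emph{spectrum} of a function is the set of $\xi$ for which its Fourier coefficient at $e^{i\xi\cdot x}$ is nonzero. The $H^s$ norm has weight $(1+|\xi|^2)^{s/2}$. We put $(\Div b)_i=\sum_j\partial_jb_{ij}$, so that $-\divg b\nabla u=\Div b\cdot\nabla u$ when $b$ is anti-symmetric.

We consider real matrices $A=\kappa a+b$ on $\T_M$ such that
\begin{equation}\label{hyp}
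0<\kappa\le1,\quad |a|\le\Lambda,\quad a\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2,\quad b^T=-b,\quad [b]_{C^\gamma}\le\Gamma .
\end{equation}
The matrix $a$ is measurable and need not be symmetric. For fixed $\kappa$, $A$ is bounded and elliptic. The classical theory therefore gives the maximum principle, continuity of solutions, Green's functions and elliptic measure, and shows that the minimum of two supersolutions is a supersolution. We use it only qualitatively. The Green's function $G_\Omega(x,y)$ solves $L$ in $x$ and $L^*$ in $y$.

For $\mu\ge0$ let $J_\mu=(\mu+L)^{-1}$ on $\T_M$, where $J_0$ acts on distributions of mean zero. Define
$$N_\mu(f)^2=\langle f,J_\mu f\rangle=\mu\norm{u}^2+\int A\nabla u\cdot\nabla u,\qquad u=J_\mu f .$$
Then $N_\mu$ is a norm, it is the same for $L$ and $L^*$, and
\begin{equation}\label{triv}
\norm{J_\mu f}\le\mu^{-1/2}N_\mu(f),\quad N_\mu(f)\le\mu^{-1/2}\norm f,\quad N_\mu(\divg E)^2\le\Lambda\kappa^{-1}\norm E^2 .
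\end{equation}

\begin{defn}
$L$ is \emph{effectively elliptic} on $\T_M$, with exponent $\gamma$ and constant $\Gamma\ge1$, if
\begin{equation}\label{E}
N_\mu(\divg E)^2\le\Gamma\lambda^\gamma\norm E^2
\end{equation}
for all $\mu\ge0$, $\lambda\ge1$, and all vector fields $E$ with spectrum in $\{|\xi|\le\lambda\}$.
\end{defn}

The first lemma shows that this property does not depend on $a$.

\begin{lem}\label{pert}
Suppose that $|A-A'|\le C\kappa$, and that the symmetric parts of $A$ and $A'$ lie between $C^{-1}\kappa I$ and $C\kappa I$. Then the corresponding norms $N_\mu$, $N_\mu'$ are comparable, with constants depending only on $C$.
\end{lem}
\begin{proof}
Let $u=J_\mu f$ and $u'=J'_\mu f$. Then $(\mu+L')(u'-u)=\divg((A'-A)\nabla u)$. By \eqref{triv}, the energy of $u'-u$ is $\lesssim\kappa\norm{\nabla u}^2$. Thus $N'_\mu(f)\lesssim N_\mu(f)$, and the roles of $A$ and $A'$ can be exchanged.
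\end{proof}

\begin{lem}\label{smooth}
Assume \eqref{E} and let $0<\sigma<1-\gamma/2$. With constants depending only on $n,\gamma,\sigma$, and for $J_\mu^*$ as well as $J_\mu$,
\begin{align}
N_\mu(\divg E)&\lesssim\Gamma^{1/2}\norm E_{H^{1-\sigma}},\label{s1}\\
N_\mu(f)&\lesssim\Gamma^{1/2}\norm f_{H^{-\sigma}}&&\text{if $f$ has spectrum in }\{|\xi|\ge\tfrac12\},\label{s2}\\
\norm{J_\mu f}&\lesssim\Gamma^{1/2}\mu^{-1+\sigma/(2-\gamma)}\norm f_{H^{-\sigma}}&&\text{if }\mu\ge1,\label{s3}\\
\norm{J_1f}_{H^\sigma}&\lesssim\Gamma\norm f_{H^{-\sigma}}.\label{s4}
\end{align}
\end{lem}
\begin{proof}
Split $E$ into pieces with $|\xi|\le1$ and $\lambda/2<|\xi|\le\lambda$, where $\lambda=2,4,\dots$. Since $\sum\lambda^{\gamma/2+\sigma-1}<\infty$, we get \eqref{s1}. Writing $f=\divg\nabla\Delta^{-1}f$ gives \eqref{s2}. If $f$ is split in the same way, \eqref{triv} and \eqref{E} give
$$\norm{J_\mu f_\lambda}\lesssim\Gamma^{1/2}\min(\mu^{-1},\mu^{-1/2}\lambda^{\gamma/2-1})\,\lambda^\sigma\norm f_{H^{-\sigma}},$$
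and summing yields \eqref{s3}. Finally, $\langle J_1f,g\rangle=\int_1^\infty\langle J_\mu f,J_\mu^*g\rangle\,d\mu$. Since $\sigma/(2-\gamma)<1/2$, \eqref{s4} follows from \eqref{s3}.
\end{proof}

\begin{lem}\label{flux}
Let $1-\gamma<\sigma<1$. For periodic $b\in C^\gamma$ and $\Phi\in W^{1,1}$,
$$\Big|\int b\,\partial_i\Phi\Big|\lesssim[b]_{C^\gamma}\Big(\norm\Phi_{L^1}+\sup_{0<|h|\le1}|h|^{-\sigma}\norm{\Phi(\cdot+h)-\Phi}_{L^1}\Big).$$
In particular, $\norm{f\,\partial_ib}_{H^{-\sigma}}\lesssim[b]_{C^\gamma}\norm f_{H^\sigma}$.
\end{lem}
\begin{proof}
Let $\phi_s$ be an even mollifier supported in $B_s$. Write
$$b=b*\phi_1*\phi_1+\sum_{s=1,1/2,\dots}b*(\phi_{s/2}+\phi_s)*(\phi_{s/2}-\phi_s).$$
In each term move the last convolution onto $\Phi$ and the derivative onto $b$. Since $|\nabla(b*\phi_s)|\lesssim s^{\gamma-1}[b]_{C^\gamma}$, the term with index $s$ carries a factor $s^{\gamma-1+\sigma}$, which is summable. For the last assertion take $\Phi=fg$ with $g\in H^\sigma$.
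\end{proof}

\section{Interior estimates of the solution}\label{int}

In Sections \ref{int}--\ref{bd} we assume \eqref{hyp} and, except in the converse part of Theorem \ref{green}, also \eqref{E}. These hypotheses hold for $L^*$ as well. Fix $\sigma$ and define $\nu$ by
\begin{equation}\label{sig}
\max(1/2,\,1-\gamma)<\sigma<1-\gamma/2,\qquad \nu(r)=\kappa+r^\gamma .
\end{equation}
Constants may depend on $n,\gamma,\sigma,\Lambda,\Gamma,M$, but never on $\kappa$.

Let $r\le M/4$. The matrix $\nu(r)^{-1}A(x_0+rx)$ satisfies \eqref{hyp} on a torus of side at least $4$, with $\kappa/\nu(r)$ in place of $\kappa$. It also satisfies \eqref{E}, because
$$\nu(r)\min\big\{\Lambda/\kappa,\ \Gamma\max(1,\lambda/r)^\gamma\big\}\lesssim\lambda^\gamma\qquad(\lambda\ge1).$$
So it suffices to work in the unit ball $B_1$ of such a torus. The constants in the next three lemmas do not depend on its side.

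Let $\mathcal P$ be the class of bounded nonnegative supersolutions $z\in H_0^1(B_1)$, extended by zero, and put
$$\mass(z)=\sup\Big\{\int A\nabla z\cdot\nabla\zeta:\ \zeta\in H_0^1(B_1),\ 0\le\zeta\le1\Big\}.$$
Let $T,T^*\in H_0^1(B_1)$ solve $LT=1$ and $L^*T^*=1$. Note that $\mass(T)=|B_1|$. Part (iii) below replaces the usual energy estimate.

\begin{lem}\label{pot}
Let $z,z'\in\mathcal P$.
\begin{enumerate}
\item[(i)] If $z\le z'$, then $\mass(z)\le\mass(z')$.
\item[(ii)] $|\int A\nabla z\cdot\nabla\zeta|\le2\mass(z)\norm\zeta_\infty$ for all bounded $\zeta\in H^1$ on the torus.
\item[(iii)] $\norm z_{H^\sigma}^2+\kappa\norm{\nabla z}^2\lesssim\mass(z)\norm z_\infty$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) By density it suffices to consider compactly supported $\zeta$. For small $\epsilon$, the $L^*$-supersolution $\zeta'=\min(T^*/\epsilon,1)$ dominates $\zeta$. Hence
$$\int A\nabla z\cdot\nabla\zeta\le\int A\nabla z\cdot\nabla\zeta'\le\int A\nabla z'\cdot\nabla\zeta'\le\mass(z').$$

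(ii) If $0\le\zeta\le1$, test with $\zeta\min(z/\epsilon,1)$, drop a nonnegative term, and let $\epsilon\to0$. This gives $\int A\nabla z\cdot\nabla\zeta\le\mass(z)$. The integral is unchanged when a constant is added to $\zeta$, so (ii) follows.

(iii) The gradient bound is (ii) with $\zeta=z$. Put $\mathcal M=\mass(z)\norm z_\infty$ and $z_\mu=\mu J_\mu z$, so that $z-z_\mu=J_\mu Lz$. By the maximum principle, $\mu J_\mu$ and $\mu J_\mu^*$ are contractions of $L^\infty$. Hence $\norm{z-z_\mu}_\infty\le2\norm z_\infty$, and by (ii) and duality $\norm{z-z_\mu}_{L^1}\le2\mass(z)/\mu$. Thus
$$\norm{z-z_\mu}^2\le4\mathcal M/\mu .$$
Moreover $\partial_\mu z_\mu=J_\mu(z-z_\mu)$, and $z_\mu\to z$ as $\mu\to\infty$. Let $f$ have spectrum in $\{|\xi|\ge1/2\}$ and $\norm f_{H^{-\sigma}}=1$. By \eqref{triv} and \eqref{s2}, $\norm{J_\mu^*f}\lesssim\mu^{-1/2}$. Using \eqref{s3} for $\mu\ge1$, we obtain for $0<\epsilon<1$
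$$\langle z,f\rangle=\epsilon\langle z,J_\epsilon^*f\rangle+\int_\epsilon^\infty\langle z-z_\mu,J_\mu^*f\rangle\,d\mu\lesssim\sqrt\epsilon\,\norm z+(1+|\log\epsilon|)\sqrt{\mathcal M}.$$
This bounds $\norm{z^\sharp}_{H^\sigma}$, where $z^\sharp$ is the part of $z$ with $|\xi|\ge1/2$. Since $z$ vanishes outside $B_1$,
$$\sqrt2\,\norm z=\norm{z(\cdot+2e_1)-z}\le\norm z+2\norm{z^\sharp}.$$
Therefore $\norm z_{H^\sigma}\lesssim\norm{z^\sharp}_{H^\sigma}$, and we absorb $\sqrt\epsilon\,\norm z$ by taking $\epsilon$ small.
\end{proof}

\begin{lem}\label{tors}
Let $G$ be the Green operator of $L$ in $B_1$. Then $G\mathbf 1_F\lesssim|F|^{2\sigma/n}$ for every measurable $F\subset B_1$. In particular $T\le C_0$. Moreover $T\ge c_0>0$ on $B_{1/2}$.
\end{lem}
\begin{proof}
Let $h\ge0$ be bounded with $\int h=1$, and let $g\in H_0^1(B_1)$ solve $L^*g=h$. Lemma \ref{pot} for $L^*$ gives
\begin{equation}\label{trunc}
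\norm{\min(g,t)}_{H^\sigma}^2+\kappa\norm{\nabla\min(g,t)}^2\lesssim t\qquad(t>0).
\end{equation}
By the Sobolev inequality, $|\{g>t\}|\lesssim t^{-n/(n-2\sigma)}$. Thus $\int h\,G\mathbf 1_F=\int_Fg\lesssim|F|^{2\sigma/n}$, which proves the first claim.

Now let $h$ be supported in $B_{1/2}$, and take $\eta\in C_0^\infty(B_1)$ equal to $1$ on $B_{1/2}$. Write $g=\sum_{j\in\Z}g_j$, where $g_j=\min(g,2^{j+1})-\min(g,2^j)$ vanishes outside $S_j=\{g>2^j\}$. By anti-symmetry,
$$\int b\nabla\eta\cdot\nabla g_j=\sum_{i,k}\int b_{ik}\,\partial_i(g_j\partial_k\eta).$$
Lemma \ref{flux}, the Cauchy--Schwarz inequality and \eqref{trunc} bound this by $C(2^j|S_j|)^{1/2}$. The same bound holds for $\kappa\int|\nabla g_j|$. Therefore
$$1=\int A\nabla\eta\cdot\nabla g\lesssim\sum_j(2^j|S_j|)^{1/2}.$$
Since $2^j|S_j|\lesssim\min(2^j,2^{-2\sigma j/(n-2\sigma)})$, the tails of the series are uniformly small. So $2^j|S_j|\gtrsim1$ for some $j$, and $\int hT=\int g\gtrsim1$.
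\end{proof}

\begin{lem}[growth lemma]\label{grow}
Let $u\in H^1(B_1)$ be a nonnegative supersolution with $|\{u\ge1\}\cap B_{1/2}|\ge\delta>0$. Then $u\ge c(\delta)>0$ in $B_{1/4}$.
\end{lem}
\begin{proof}
For $0<s\le1$, divide $B_{1/2}$ into the sets $F$, $Z$, $O$ on which $u\ge s$, $s/2<u<s$, and $u\le s/2$, respectively. The function $z=\min(c_0u/s,T)$ belongs to $\mathcal P$, and $\norm z_{H^\sigma}\lesssim1$ by Lemmas \ref{pot} and \ref{tors}. We have $z\ge c_0$ on $F$ and $z\le c_0/2$ on $O$. So for $|h|\le1$, the set of $x$ with $x\in F$ and $x+h\in B_{1/2}\setminus F$ has measure $\lesssim|h|^{2\sigma}+|Z|$.

Divide a translation by $y\in B_1$ into $k$ equal steps. As $B_{1/2}$ is convex,
$$|\{x\in F:\ x+y\in O\}|\lesssim k^{1-2\sigma}+k|Z|.$$
Integrating in $y$ gives $\delta|O|\lesssim k^{1-2\sigma}+k|Z|$. Because $\sigma>1/2$, it follows that $|O|\ge\epsilon$ implies $|Z|\ge c(\delta,\epsilon)$. The sets $Z$ for $s=1,1/2,\dots$ are disjoint. Hence for each $\epsilon>0$ there is $s\ge s_0(\delta,\epsilon)>0$ with $|B_{1/2}\setminus F|<\epsilon$.

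Let $G'$ be the Green operator of $B_{1/2}$, to which Lemma \ref{tors} applies after rescaling. Choose $c$ so that $y=cs\,G'\mathbf 1_F\le s$. The function $(y-u)^+$ vanishes on $F$, and testing with it shows that $u\ge y$. On $B_{1/4}$ we have $G'\mathbf 1_F\ge c'-C\epsilon^{2\sigma/n}$. Taking $\epsilon$ small finishes the proof.
\end{proof}

\begin{thm}[H\"older continuity and Harnack inequality]\label{harn}
There are $C,\alpha>0$, independent of $\kappa$, such that every solution $u$ in a ball $B(x_0,r)$ with $r\le M/4$ satisfies
$$\osc_{B(x_0,s)}u\le C(s/r)^\alpha\osc_{B(x_0,r)}u\qquad(0<s<r).$$
If $u\ge0$, then $\sup_{B(x_0,r/2)}u\le C\inf_{B(x_0,r/2)}u$.
\end{thm}
\begin{proof}
We may assume that the ball is $B_1$ and that $u$ solves the equation near its closure. One of the functions $\sup u-u$ and $u-\inf u$ is at least $\frac12\osc u$ on half of $B_{1/2}$. Lemma \ref{grow} gives $\osc_{B_{1/4}}u\le(1-c)\osc_{B_1}u$, and iteration proves the first claim.

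Let $u\ge0$, $x\in B_{1/10}$ and $s\le1/10$. Applying Lemma \ref{grow} in dyadically growing balls, we find $q>0$ such that
$$\inf_{B(x,1/5)}u\gtrsim s^q\inf_{B(x,s)}u.$$
Choose $x$ to maximize $(\frac1{10}-|x|)^qu(x)$, and put $d=\frac12(\frac1{10}-|x|)$. Then $u\le2^qu(x)$ on $B(x,d)$. By the first claim, $u\ge u(x)/2$ on $B(x,cd)$. Hence
$$\inf_{B_{1/10}}u\gtrsim d^qu(x)\gtrsim\sup_{B_{1/20}}u.$$
A chain of balls completes the proof.
\end{proof}

\section{Green's functions}\label{gr}

Put $\Phi(r)=r^{2-n}/\nu(r)$ and $\delta(y)=\dist(y,\partial\Omega)$.

\begin{thm}\label{green}
Assume \eqref{hyp}. The following are equivalent, with constants that control each other independently of $\kappa$.
\begin{enumerate}
\item[(i)] $L$ is effectively elliptic on $\T_M$ with exponent $\gamma$.
\item[(ii)] For every domain $\Omega$ with $\diam\Omega\le M/8$ we have $G_\Omega(x,y)\lesssim\Phi(|x-y|)$, and $G_\Omega(x,y)\gtrsim\Phi(|x-y|)$ when $|x-y|\le\delta(y)/2$.
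\end{enumerate}
\end{thm}
\begin{proof}
Assume (i), and normalize as in Section \ref{int}. By Lemma \ref{tors} for $L^*$, the function $g=G_{B_1}(\cdot,0)$ satisfies $\int g\approx1$ and $\int_Fg\lesssim|F|^{2\sigma/n}$. Hence its integral over a fixed annulus $\{\epsilon\le|x|\le1-\epsilon\}$ is $\approx1$. By Harnack's inequality, $g\approx1$ on $\{|x|=1/2\}$. Undoing the normalization,
$$G_{B(y,2s)}(x,y)\approx\Phi(s)\qquad\text{if }|x-y|=s\le M/8 .$$
The lower bound in (ii) follows by monotonicity in the domain. By the maximum principle, $G_{B(y,2s)}(\cdot,y)-G_{B(y,s)}(\cdot,y)\lesssim\Phi(s)$ in $B(y,s)$. Summing over $s=2^k|x-y|$ gives the upper bound.

Assume (ii). Let $r\le M/16$, $\tau=r^2/\nu(r)$, $\mu=\epsilon/\tau$ and $B=B(y,r)$. The kernel of $J_\mu$ dominates that of the Dirichlet resolvent in $B$, and so it is at least
$$G_B(x,y)-\mu\int_BG_B(x,z)G_B(z,y)\,dz .$$
One of $|x-z|$ and $|z-y|$ is at least $|x-y|/2$, and $\int_{B_{2r}}\Phi(|z|)\,dz\lesssim\tau$. So the integral is $\lesssim\tau\Phi(|x-y|)$. Fix $\epsilon$ small. Then the kernel of $\mathcal K=\mu J_\mu$ is $\gtrsim r^{-n}$ for $|x-y|\le r/2$. Also $\mathcal K1=\mathcal K^*1=1$. If $u^\sharp$ is the part of $u$ with $|\xi|\ge1/(4r)$, Plancherel's theorem gives
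$$\norm{u^\sharp}^2\lesssim\frac12\iint(u(x)-u(y))^2\,\mathcal K(x,y)\,dx\,dy=\langle u-\mathcal Ku,u\rangle .$$
Suppose that $Lu\in L^2$, and put $w=u-\mathcal Ku=J_\mu Lu$. Then $\norm w\le\norm{Lu}/\mu$, $\langle Lw,w\rangle\le\norm{Lu}^2/\mu$, and $\mu w=L\mathcal Ku$. Hence
$$\norm{u^\sharp}^2\lesssim\norm w^2+\mu^{-1}\langle L(u-w),u-w\rangle\lesssim\tau\langle Lu,u\rangle+\tau^2\norm{Lu}^2 .$$

Now let $f$ have spectrum in $\{|\xi|\ge\lambda\}$, where $\lambda\ge2\pi/M$. Take $r=1/(4\lambda)$ and $u=J_{\mu'}f$ with any $\mu'\ge0$. Since $\norm{Lu}\le2\norm f$,
$$N_{\mu'}(f)^2=\langle f,u^\sharp\rangle\lesssim\norm f\big(\sqrt\tau\,N_{\mu'}(f)+\tau\norm f\big).$$
Thus $N_{\mu'}(f)\lesssim\lambda^{\gamma/2-1}\norm f$. Applying this to the dyadic pieces of $\divg E$ and summing gives \eqref{E}.
\end{proof}

\section{Estimates on the boundary and elliptic measure}\label{bd}

Let $\Omega$ be an NTA domain \cite{JK} with $\diam\Omega\le M/8$. That is, $\Omega$ has interior and exterior corkscrew points and Harnack chains. For $Q\in\partial\Omega$ let $\Delta(Q,r)=B(Q,r)\cap\partial\Omega$, and let $A_r(Q)$ be an interior corkscrew point. Constants may now also depend on the NTA constants, and radii are smaller than a fixed multiple of the NTA radius.

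\begin{lem}[boundary H\"older continuity]\label{bh}
Let $u\ge0$ be a continuous subsolution in $\Omega\cap B(Q,r)$ that vanishes continuously on $\Delta(Q,r)$. Then
$$\sup_{\Omega\cap B(Q,s)}u\le C(s/r)^\alpha\sup_{\Omega\cap B(Q,r)}u\qquad(0<s<r).$$
\end{lem}
\begin{proof}
Extended by zero, $w=(u-\epsilon)^+$ is a subsolution in $B(Q,r)$. It vanishes on an exterior corkscrew ball at every scale. Apply Lemma \ref{grow} to $\sup w-w$ in the balls $B(Q,4^{-k}r)$, and let $\epsilon\to0$.
\end{proof}

Two consequences are derived in \cite[Section 4]{JK} from Harnack's inequality, Lemma \ref{bh} and the maximum principle alone, so their constants do not depend on $\kappa$. The first is $\omega^{A_r(Q)}(\Delta(Q,r))\gtrsim1$. The second is Carleson's estimate: a nonnegative solution in $\Omega\cap B(Q,2r)$ that vanishes on $\Delta(Q,2r)$ is at most $Cu(A_r(Q))$ in $\Omega\cap B(Q,r)$.

\begin{thm}\label{cfms}
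There is $C_1$ such that the following hold uniformly in $\kappa$.
\begin{enumerate}
\item[(i)] $\omega^x(\Delta(Q,r))\approx r^{n-2}\nu(r)\,G_\Omega(x,A_r(Q))$ for $x\in\Omega\setminus B(Q,C_1r)$.
\item[(ii)] $\omega^x(\Delta(Q,2r))\lesssim\omega^x(\Delta(Q,r))$ for $x\in\Omega\setminus B(Q,2C_1r)$.
\item[(iii)] If $u_1,u_2>0$ are solutions in $\Omega\cap B(Q,C_1r)$ vanishing continuously on $\Delta(Q,C_1r)$, then $u_1/u_2\approx u_1(A_r(Q))/u_2(A_r(Q))$ in $\Omega\cap B(Q,r)$.
\end{enumerate}
\end{thm}
\begin{proof}
Write $A_r=A_r(Q)$. On $\partial B(A_r,\delta(A_r)/2)$ we have $G_\Omega(\cdot,A_r)\lesssim\Phi(r)$ and $\omega^{(\cdot)}(\Delta(Q,r))\gtrsim1$. The maximum principle gives the lower bound in (i).

For the upper bound, let $T\in H_0^1(B(Q,2r))$ solve $LT=1$, and extend it by zero. By Lemma \ref{tors}, $T\gtrsim r^2/\nu(r)$ on $B(Q,r)$. Since $T(x)=0$,
$$\int_{\partial\Omega}T\,d\omega^x=-\int_\Omega A\nabla T\cdot\nabla_yG_\Omega(x,y)\,dy .$$
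Extend $G_\Omega(x,\cdot)$ by zero, and multiply it by a cutoff that equals $1$ on $B(Q,2r)$ and is supported in $B(Q,3r)$. This does not change the integral. Lemma \ref{pot}(ii) and Carleson's estimate for $L^*$ then give
$$\frac{r^2}{\nu(r)}\,\omega^x(\Delta(Q,r))\lesssim r^n\sup_{\Omega\cap B(Q,3r)}G_\Omega(x,\cdot)\lesssim r^nG_\Omega(x,A_r).$$

Part (ii) follows from (i), Harnack's inequality for $L^*$, and $\nu(2r)\le2\nu(r)$. Part (iii) follows as in \cite[Lemma 4.10]{JK}. That argument uses the maximum principle, the estimates of Harnack and Carleson, and (i) in NTA subdomains. The factor in (i) is used only at comparable radii, so it cancels.
\end{proof}

\section{Construction of the anti-symmetric part}\label{con}

Our main result is the following.

\begin{thm}\label{main}
Let $n\ge3$ and $0<\gamma<1$. There is a $\Z^n$-periodic anti-symmetric matrix $b\in C^\gamma(\mathbb R^n)$ with the following property. For every integer $M\ge1$, every $0<\kappa\le1$ and every $a$ on $\T_M$ as in \eqref{hyp}, the operator $L=-\divg(\kappa a+b)\nabla$ is effectively elliptic with exponent $\gamma$ and a constant depending only on $n,\gamma,\Lambda$.

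Consequently, let $\Omega$ be a bounded NTA domain and let $a$ be a measurable matrix on $\Omega$ with ellipticity constant $\Lambda$. Then the estimates of Theorem \ref{harn}, Theorem \ref{green}(ii), Lemma \ref{bh} and Theorem \ref{cfms} hold in $\Omega$ for all $0<\kappa\le1$, with constants depending only on $n,\gamma,\Lambda$ and $\Omega$.
\end{thm}

The second assertion follows from the first. Choose $M\ge8\diam\Omega$, extend $a$ by the identity to a period cube, and periodize. We turn to the construction.

For a smooth, $\Z^n$-periodic, divergence-free field $Z$ of mean zero, put $(\mathcal SZ)_{ij}=\Delta^{-1}(\partial_jZ_i-\partial_iZ_j)$. This matrix is anti-symmetric and $\Div\mathcal SZ=Z$. Hence
\begin{equation}\label{skew}
Z(x/r)\cdot\nabla g=-\divg\big(r(\mathcal SZ)(x/r)\nabla g\big).
\end{equation}

Fix disjoint closed intervals $I_1,\dots,I_{n-1}\subset(0,1/2)$. Choose smooth $1$-periodic functions $\alpha_l$ and $\omega_l$, supported in $\pm I_l+\Z$, with $\alpha_l$ odd and nonzero, and $\omega_l$ even with mean $1$. With indices taken modulo $n$, put
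$$X_i(y)=\prod_{l=1}^{n-1}\alpha_l(y_{i+l}),\qquad W_i(y)=\prod_{l=1}^{n-1}\omega_l(y_{i+l}),\qquad V=\sum_{i=1}^n(\Delta X_i)\,e_i,$$
normalized so that $\int_{\T_1}|\nabla X_i|^2=1$. The functions $X_i$ and $W_i$ do not depend on $y_i$, and $X_i$ and $X_iW_i$ have mean zero. For $i\ne j$, the supports of $X_i,W_i$ are disjoint from those of $X_j,W_j$, as one sees by looking at a coordinate $y_k$ with $k\ne i,j$. Put $S_0=\mathcal SV$ and $S_i=\mathcal S((W_i-1)e_i)$.

Fix an integer $m$ so large that
$$\gamma_1=\gamma(m+10)/m<\min(1,2\gamma),$$
and fix $\sigma$ with $\max(1/2,1-\gamma)<\sigma<1-\gamma_1/2$. Let $\rho$ be a large integer, let $R=\rho^{m+10}$, and define $P>0$ by
$$2(1+P^2)^m=R^\gamma=\rho^{m\gamma_1}.$$
Then $P^2\approx\rho^{\gamma_1}$, $1+P^2\le\rho^{\gamma_1}$, and $\varepsilon=P^2/\rho\to0$ as $\rho\to\infty$. \emph{Until $\rho$ is fixed, implicit constants depend only on $n,\gamma,m,\sigma$ and the profiles above.} Put
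\begin{gather*}
\nu_j=(1+P^2)^{-j-1}\quad(-1\le j<m),\qquad\nu_m=\nu_{m-1}/2=R^{-\gamma},\\
\psi_j=P\nu_j\quad(0\le j<m),\qquad\psi_m=\nu_m,\qquad r_j=\rho^{-j},\qquad U_j=P\nu_j/r_j .
\end{gather*}
Since $\nu_j/\nu_{j+1}\le\rho$, the numbers $U_j$ are nondecreasing.

Starting from $\mathsf B_{-1}=0$, define $v_j=\Div\mathsf B_j$ and, for $0\le j\le m$,
\begin{equation}\label{B}
\mathsf B_j=\mathsf B_{j-1}+\psi_jS_0(x/r_j)+r_j\sum_{i=1}^n(v_{j-1})_i\,S_i(x/r_j).
\end{equation}
Then
\begin{equation}\label{v}
v_j=\frac{\psi_j}{r_j}V(x/r_j)+\sum_i(v_{j-1})_iW_i(x/r_j)e_i+z_j,\qquad|z_j|\lesssim r_j|\nabla v_{j-1}| .
\end{equation}
Thus, up to the small term $z_j$, the previous flow runs along the new pipes. Finally, put
$$b=\sum_{k\ge0}R^{-\gamma k}\mathsf B_m(R^kx).$$
Let $b_K$ be the sum over $0\le k<K$, and let
$$w_K=\Div b_K,\qquad L_K=-R^{-\gamma K}\Delta+w_K\cdot\nabla .$$
The correctors of $L_K$ are the functions $\chi_i$ on $\T_1$ with mean zero and $L_K(x_i+\chi_i)=0$.

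\begin{lem}\label{basic}
We have $|\nabla^lv_j|\lesssim_lU_jr_j^{-l}$ and $[b]_{C^\gamma}+[b_K]_{C^\gamma}\lesssim1$. Moreover, there is a number $t_K$ such that
\begin{equation}\label{tK}
R^{-\gamma K}\int_{\T_1}(e_i+\nabla\chi_i)\cdot(e_j+\nabla\chi_j)=t_K\delta_{ij}.
\end{equation}
\end{lem}
\begin{proof}
The first bound follows from \eqref{B} by induction on $j$. Next, $P\nu_j\lesssim r_j^\gamma$. For $j<m$ this holds because $\gamma_1>\gamma$, and for $j=m$ because $P\le\rho^\gamma$. Hence $\mathsf B_j-\mathsf B_{j-1}$ is $O(r_j^\gamma)$ and its gradient is $O(r_j^{\gamma-1})$. So $b$ and $b_K$ are sums of terms of size $O(s^\gamma)$ with gradients $O(s^{\gamma-1})$, where the scales $s$ are distinct powers of $\rho$. This gives the H\"older bound.

Let an orthogonal map $O$ act on vector fields by $v\mapsto Ov(O^{-1}\cdot)$. The cyclic shift of the coordinates fixes $V$, and each coordinate reflection sends $V$ to $-V$. All these maps commute with the operation $v\mapsto\Div\sum_ir v_iS_i(x/r)$. So they send $w_K$ to $\pm w_K$. The quadratic form on the left of \eqref{tK} is
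$$e\mapsto R^{-\gamma K}|e|^2+N_0(w_K\cdot e)^2.$$
It is unchanged when $w_K$ is replaced by $-w_K$, because $N_0$ is the same for $L_K$ and $L_K^*$. It is therefore invariant under the reflections and the shift, and so it is a multiple of $|e|^2$.
\end{proof}

\begin{prop}\label{ind}
If $\rho$ is large enough, the following hold for all $K\ge0$.
\begin{enumerate}
\item[(a)] $1/2\le t_K\le2$.
\item[(b)] Let $M\ge1$ be an integer. Let $v^\circ$ be the divergence of a smooth anti-symmetric matrix on $\T_M$, with $\norm{v^\circ}_{C^1}\le\rho^{-9}$. Then $L_K+v^\circ\cdot\nabla$ is effectively elliptic on $\T_M$ with exponent $\gamma_1$ and constant $\rho^3$.
\end{enumerate}
\end{prop}
\begin{proof}
For $K=0$ we have $t_0=1$, and (b) follows from \eqref{triv}. Let $K\ge1$ and assume the proposition for $K-1$. No constant below depends on $K$ or $M$.

\step1 \emph{High frequencies.} In the variable $y=Rx$, the operator $L_K+v^\circ\cdot\nabla$ is $R^{2-\gamma}$ times
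\begin{equation}\label{resc}
L_{K-1}+v'\cdot\nabla\quad\text{on }\T_{RM},\qquad v'(y)=R^{\gamma-1}(v_m+v^\circ)(y/R).
\end{equation}
By Lemma \ref{basic}, $\norm{v'}_{C^1}\lesssim P\rho^{-10}+R^{\gamma-1}\rho^{-9}$, which is at most $\rho^{-9}$ for large $\rho$. So (b) holds for \eqref{resc}. Scaling back, for $E$ with spectrum in $\{|\xi|\le\lambda\}$ we get
$$N_\mu(\divg E)^2\le\rho^3R^\gamma\max(1,\lambda/R)^{\gamma_1}\norm E^2 .$$
Since $R^\gamma=\rho^{m\gamma_1}$ and $\gamma<\gamma_1$, this proves the bound in (b) for $\lambda\ge\rho^m$.

\step2 \emph{A chain of homogenized operators.} Put $t=t_{K-1}$, $\tilde\nu_m=t\nu_m$, and $\tilde\nu_{j-1}=\tilde\nu_j+\psi_j^2/\tilde\nu_j$. Then
$$\tilde\nu_{m-1}/\nu_{m-1}=(t+t^{-1})/2\in[1,5/4].$$
If $j<m$ and $s=\tilde\nu_j/\nu_j$, then $\tilde\nu_{j-1}/\nu_{j-1}=(s+P^2/s)/(1+P^2)$ lies between $s$ and $1/s$. Hence
\begin{equation}\label{trap}
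4/5\le\tilde\nu_j/\nu_j\le5/4\qquad(-1\le j<m).
\end{equation}
Let $L^{(j)}=-\tilde\nu_j\Delta+(v_j+v^\circ)\cdot\nabla$. We study the solutions of
$$(\mu+L^{(j)})u_j=f\quad(j_0\le j\le m),\qquad(\mu+L_K+v^\circ\cdot\nabla)u=f$$
in two cases at once.
\begin{itemize}
\item[(I)] $0\le j_0\le m$, and $f=\divg E$ where $E$ has spectrum in $\{|\xi|\le\rho^{j_0}\}$. Also $0\le\mu\le\nu_{j_0}/r_{j_0}^2$, the solutions are periodic, and we put $\mathcal D=\nu_{j_0}^{-1/2}\norm E$.
\item[(II)] $j_0=-1$, $M=1$, and $\mu,f,v^\circ,\mathcal D$ are all zero. The functions $u_j-x_1$ and $u-x_1$ are periodic.
\end{itemize}
Define
$$D_j^2=\mu\norm{u_j}^2+\tilde\nu_j\norm{\nabla u_j}^2,\qquad D^2=\mu\norm u^2+R^{-\gamma K}\norm{\nabla u}^2,\qquad\mathcal H_j=D_j+\mathcal D.$$
Testing the equation with $-\Delta u_j$ gives $\nu_j\norm{\nabla^2u_j}\lesssim U_j\norm{\nabla u_j}+\norm f$. In case (I) we have $\norm f\le\rho^{j_0}\norm E$ and $\nu_{j_0}/\nu_j\le\rho^{j-j_0}$. In both cases, therefore,
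\begin{equation}\label{H2}
\norm{\nabla u_j}+\frac{r_j}P\norm{\nabla^2u_j}\lesssim\nu_j^{-1/2}\mathcal H_j,\qquad\mu\le\nu_j/r_j^2 .
\end{equation}
In Steps 3 and 4 we prove that
\begin{equation}\label{casc}
D_j^2=D_{j-1}^2+O(\varepsilon\mathcal H_{j-1}^2)\quad(j_0<j\le m),\qquad D^2=D_m^2+O(\varepsilon\mathcal H_m^2).
\end{equation}

\step3 \emph{From level $j-1$ to level $j$.} Abbreviate
$$r=r_j,\quad\psi=\psi_j,\quad\nu=\tilde\nu_j,\quad\bar\nu=\tilde\nu_{j-1},\quad\bar u=u_{j-1},\quad\bar v=v_{j-1},\quad\mathcal H=\mathcal H_{j-1}.$$
Put $p=\psi/\nu$ and $\ell=r_{j-1}/P$. Then $1/2\le p\lesssim P$ and $\bar\nu=\nu(1+p^2)\approx p\psi$. Moreover
\begin{equation}\label{small}
pr/\ell\lesssim\varepsilon,\qquad|\bar v|+\ell|\nabla\bar v|\lesssim\bar\nu/\ell,\qquad r|v^\circ|/\nu\lesssim\rho^{-8}\lesssim\varepsilon .
\end{equation}
Below, $X_i$, $W_i$ and their derivatives are evaluated at $x/r$. Put
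$$g_i=\partial_i\bar u,\qquad\theta=pr\sum_iX_ig_i,\qquad\tilde u=\bar u+\theta.$$
We use \eqref{v}, the disjointness of the supports, and $\partial_iX_i=\partial_iW_i=0$. In particular $V\cdot\nabla X_i=0$. We find
\begin{align*}
L^{(j)}\tilde u-L^{(j-1)}\bar u={}&-\divg\Big(\psi r\sum_iX_i\nabla g_i\Big)-\psi\sum_k\Big(\sum_i\partial_kX_i\,e_i\Big)\cdot\nabla g_k\\
&+\psi p\sum_i(1+X_i\Delta X_i)\,\partial_ig_i-\divg\Big(r\sum_i\bar v_iS_i(x/r)\nabla\bar u\Big)\\
&+pr\sum_iW_iX_i\,\partial_i(\bar v_ig_i)+\divg\big((z_j+v^\circ)\theta\big).
\end{align*}
The last line is $(v_j+v^\circ-\psi r^{-1}V)\cdot\nabla\theta$, computed in divergence form.

The fields $\sum_i\partial_kX_i\,e_i$, $(1+X_i\Delta X_i)e_i$ and $W_iX_ie_i$ are divergence-free and have mean zero. By \eqref{skew}, the right side is therefore $\divg F$, where
$$|F|\lesssim(\psi pr+pr^2|\bar v|)\,|\nabla^2\bar u|+\big(r|\bar v|+pr^2|\nabla\bar v|+pr|v^\circ|\big)|\nabla\bar u| .$$
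By \eqref{H2} and \eqref{small},
$$\norm F\lesssim\varepsilon\psi\bar\nu^{-1/2}\mathcal H\approx\varepsilon\nu^{1/2}\mathcal H,\qquad\sqrt\mu\,\norm\theta\lesssim\varepsilon\mathcal H.$$
Now $(\mu+L^{(j)})(\tilde u-u_j)=\divg F+\mu\theta$. So \eqref{triv} shows that the energy norm of $\tilde u-u_j$ is $O(\varepsilon\mathcal H)$.

It remains to compute the energy of $\tilde u$. We have
$$\nabla\tilde u=\sum_i(e_i+p\nabla X_i)g_i+pr\sum_iX_i\nabla g_i.$$
The second sum has norm $O(\varepsilon\bar\nu^{-1/2}\mathcal H)$. The mean of $(e_i+p\nabla X_i)\cdot(e_k+p\nabla X_k)$ is $(1+p^2)\delta_{ik}$. Write its oscillating part as a divergence and integrate by parts. This gives
$$\nu\Big\Vert\sum_i(e_i+p\nabla X_i)g_i\Big\Vert^2=\bar\nu\norm{\nabla\bar u}^2+O\big(\bar\nu r\norm{\nabla\bar u}\norm{\nabla^2\bar u}\big)=\bar\nu\norm{\nabla\bar u}^2+O(\varepsilon\mathcal H^2).$$
The first part of \eqref{casc} follows.

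\step4 \emph{From level $m$ to $L_K$.} We work in the variable $y=Rx$, which multiplies all energies by the same factor. We keep the name $\mu$ for the rescaled parameter. The two operators become
$$L'=L_{K-1}+v'\cdot\nabla,\qquad\bar L=-t\Delta+v'\cdot\nabla,$$
and $N_\mu$ now refers to $L'$. Let $\bar u$ and $\mathcal H$ be the rescaled $u_m$ and $\mathcal H_m$. Then \eqref{H2} gives
\begin{equation}\label{slow}
\norm{\nabla\bar u}\lesssim\mathcal H,\qquad\norm{\nabla^2\bar u}\lesssim\rho^{-9}\mathcal H,\qquad\sqrt\mu\le\rho^{-10}.
\end{equation}
Write $\kappa'=R^{-\gamma(K-1)}$ and $w=w_{K-1}$, and let $\chi_i$ be the correctors of $L_{K-1}$.

\smallskip\noindent\underline{Claim.} $\norm{\chi_i}_{H^\sigma(\T_1)}\lesssim\rho^6$.

By the induction hypothesis, Lemma \ref{smooth} applies to $L_{K-1}$ on $\T_1$ with exponent $\gamma_1$ and $\Gamma=\rho^3$. Thus $\norm{J_sh}\lesssim s^{-1/2}\rho^{3/2}\norm h_{H^{-\sigma}}$ for $h$ of mean zero. The components $w_i$ of $w$ satisfy $\norm{w_i}_{H^{-\sigma}}\lesssim1$ by Lemma \ref{flux}. Take $s=c\rho^{-3}$ with $c$ small in the identity $\chi_i=sJ_s\chi_i-J_sw_i$. The first term is absorbed, and $\norm{\chi_i}\lesssim\rho^3$. Since $\chi_i=J_1(\chi_i-w_i)$, the claim follows from \eqref{s4}.

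\smallskip
Remove from the periodic part of $\bar u$ the frequencies with $|\xi|>1$, and call the result $\hat u$. Then $\norm{\bar u-\hat u}_{H^2}\lesssim\rho^{-9}\mathcal H$. Put $\theta=\sum_i\chi_i\partial_i\hat u$ and $\tilde u=\hat u+\theta$. A direct computation gives
\begin{align*}
(\mu+L')\tilde u-(\mu+\bar L)\bar u={}&\mu(\tilde u-\bar u)+\divg(v'\theta)+\bar L(\hat u-\bar u)\\
&+\sum_{i,k}\Theta_{ik}\,\partial_i\partial_k\hat u-\kappa'\sum_i\chi_i\,\Delta\partial_i\hat u ,
\end{align*}
where $\Theta$ is the symmetric part of the matrix $(t-\kappa')\delta_{ik}-2\kappa'\partial_k\chi_i+w_k\chi_i$. Testing the equation for $\chi_k$ with $\chi_i$ and using \eqref{tK}, we see that $\Theta$ has mean zero. Also $\kappa'\norm{\nabla\chi_i}_{L^2(\T_1)}^2\le t$. So Lemma \ref{flux} and the Claim give $\norm\Theta_{H^{-\sigma}(\T_1)}\lesssim\rho^6$.

Let $h$ be $\Z^n$-periodic, and let $\varphi$ have spectrum in $\{|\xi|\le1\}$. The translates of this ball by $2\pi\Z^n$ are disjoint. Hence
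$$\norm{h\varphi}_{H^s}\lesssim\norm h_{H^s(\T_1)}\norm\varphi\qquad(|s|\le1).$$
If $h$ has mean zero, then $h\varphi$ has spectrum in $\{|\xi|\ge1\}$.

We now estimate the error, using Lemma \ref{smooth} for $L'$ with $\Gamma=\rho^3$. This is allowed by Step 1.
\begin{itemize}
\item The last two sums have $H^{-\sigma}$ norm $\lesssim\rho^{6-9}\mathcal H$, and \eqref{s2} applies to them.
\item Since $1-\sigma<\sigma$, we have $\norm{v'\theta}_{H^{1-\sigma}}\lesssim\norm{v'}_{C^1}\norm\theta_{H^\sigma}\lesssim\rho^{-9+6}\mathcal H$, and \eqref{s1} applies.
\item $\bar L(\hat u-\bar u)$ is the divergence of a field with $H^1$ norm $\lesssim\rho^{-9}\mathcal H$, and \eqref{s1} applies.
\item By \eqref{triv}, $N_\mu(\mu(\tilde u-\bar u))\le\sqrt\mu\,\norm{\tilde u-\bar u}\lesssim\rho^{-4}\mathcal H$.
\end{itemize}
Altogether, the energy norm of $\tilde u-u$ is $\lesssim\rho^{-3/2}\mathcal H\lesssim\varepsilon\mathcal H$.

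By \eqref{tK} and the same disjointness of spectra,
$$\kappa'\Big\Vert\sum_i(e_i+\nabla\chi_i)\partial_i\hat u\Big\Vert^2=t\norm{\nabla\hat u}^2 .$$
The remaining part $\sum_i\chi_i\nabla\partial_i\hat u$ of $\nabla\tilde u$ has norm $\lesssim\rho^{-3}\mathcal H$. With \eqref{slow}, this proves the second part of \eqref{casc}.

\step5 \emph{Conclusion.} Since $m$ is fixed, \eqref{casc} gives $D^2=D_{j_0}^2+O(\varepsilon\mathcal H_{j_0}^2)$.

In case (II), $u_{-1}=x_1$, so $t_K=\tilde\nu_{-1}(1+O(\varepsilon))$. As $\nu_{-1}=1$, \eqref{trap} gives (a) for large $\rho$.

In case (I), $D_{j_0}\lesssim\mathcal D$ by \eqref{triv}. Hence
$$N_\mu(\divg E)^2=D^2\lesssim\nu_{j_0}^{-1}\norm E^2$$
for the operator in (b). If $\mu>\nu_{j_0}/r_{j_0}^2$, the same bound follows directly from \eqref{triv}. Given $1\le\lambda\le\rho^m$, let $j_0$ be the least integer with $\lambda\le\rho^{j_0}$. Then $\nu_{j_0}^{-1}\le\rho^{\gamma_1(j_0+1)}\le\rho^2\lambda^{\gamma_1}$. For large $\rho$ the implicit constant is at most $\rho$. Together with Step 1, this proves (b).
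\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\rho$ as in Proposition \ref{ind}. Constants may now depend on $\rho$. Let $0\le k\le K$. Rescale $L_K$ as in \eqref{resc} $k$ times, and apply (b) with $\lambda=1$. This gives
$$N_\mu(\divg E)^2\le\rho^3R^{\gamma k}\norm E^2\qquad\text{if $E$ has spectrum in }\{|\xi|\le R^k\}.$$
For every $E$ we also have $N_\mu(\divg E)^2\le R^{\gamma K}\norm E^2$ by \eqref{triv}. So $L_K$ satisfies \eqref{E} with exponent $\gamma$ and constant $\rho^3R^\gamma$.

Given $\kappa$, choose $K$ with $R^{-\gamma(K+1)}<\kappa\le R^{-\gamma K}$. Then $|b-b_K|\lesssim\kappa$. So $\kappa a+b$ differs from the matrix $R^{-\gamma K}I+b_K$ of $L_K$ by $O(\kappa)$. Lemma \ref{pert} completes the proof.
\end{proof}

\section{The limit $\kappa\to0$ and Lipschitz coefficients}\label{lim}

The first result gives solutions of the Dirichlet problem, with arbitrary continuous data, for a matrix whose symmetric part is zero. Uniqueness is not asserted. By Lemma \ref{flux}, the distribution $\divg(b\nabla u)$ is defined for $u\in H^\sigma_{\rm loc}$ when $\sigma>1-\gamma$.

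\begin{cor}
Let $b$ be as in Theorem \ref{main}, and let $\Omega$ be a bounded NTA domain. There are a sequence $\kappa_j\to0$ and probability measures $\omega_0^x$ on $\partial\Omega$, doubling as in Theorem \ref{cfms}(ii), with the following property. For every $f\in C(\partial\Omega)$, the solutions for $\kappa_jI+b$ with data $f$ converge uniformly on $\overline\Omega$ to $u(x)=\int f\,d\omega_0^x$. This function belongs to $H^\sigma_{\rm loc}(\Omega)$ for all $\sigma<1-\gamma/2$, and
$$\divg(b\nabla u)=0\ \text{ in }\Omega,\qquad u=f\ \text{ on }\partial\Omega .$$
\end{cor}
\begin{proof}
The solutions $u_\kappa$ are equicontinuous on $\overline\Omega$. This follows from Theorem \ref{harn} and from Lemma \ref{bh} applied to $(u_\kappa-f(Q)\mp\epsilon)^\pm$. A diagonal argument and the maximum principle give $\kappa_j$ and $\omega_0^x$. The doubling property passes to weak limits.

We may assume $0\le f\le1$. In a normalized interior ball, $\min(u_\kappa,T/c_0)$ equals $u_\kappa$ on $B_{1/2}$. By Lemma \ref{pot}, $u_\kappa$ is bounded in $H^\sigma_{\rm loc}$ and $\sqrt\kappa\,\nabla u_\kappa$ is bounded in $L^2_{\rm loc}$. Hence $\kappa\Delta u_\kappa\to0$ in distributions. By interpolation, $u_{\kappa_j}\to u$ in $H^{\sigma'}_{\rm loc}$ for $\sigma'<\sigma$, and Lemma \ref{flux} lets us pass to the limit in the remaining term.
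\end{proof}

We finish by showing that Theorem \ref{main} fails for $\gamma=1$.

\begin{prop}\label{sharp}
Let $b$ be continuous and anti-symmetric in $\Omega$. Suppose that Harnack's inequality holds for $-\divg(\kappa I+b)\nabla$ with one constant $C$, for all $0<\kappa\le1$ and all balls in $\Omega$. Then $\Div b=0$ at every point where $b$ is differentiable. If $b$ is Lipschitz, the operator is therefore $-\kappa\Delta$, and its Green's function tends to infinity as $\kappa\to0$.
\end{prop}
\begin{proof}
Let $b$ be differentiable at $x_0$, and put $v=\Div b(x_0)$. Fix $\epsilon>0$ and take $\kappa=\epsilon r$. Subtracting a constant anti-symmetric matrix does not change the operator. So Harnack's inequality holds in $B_1$, with constant $C$, for the matrices
$$\epsilon I+r^{-1}\big(b(x_0+rx)-b(x_0)\big).$$
As $r\to0$, they converge uniformly to a matrix whose operator is $-\epsilon\Delta+v\cdot\nabla$. Their solutions with boundary values $e^{v\cdot x/\epsilon}$ are positive and converge in $H^1(B_1)$ to $e^{v\cdot x/\epsilon}$. Hence $e^{|v|/\epsilon}\le C$ for every $\epsilon$, and $v=0$. The last assertion follows from Rademacher's theorem.
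\end{proof}

\end{document}
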